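\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cat}[1]{\mathrm{CAT}(#1)}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The limits of fixed-point rigidity]{Torsion groups and the limits of fixed-point rigidity in CAT(0) geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hou, Izeki, Ji, Karlsson and Wu proved that a finitely generated group of bounded exponent fixes a point whenever it acts on a finite-dimensional complete CAT(0) space. We study arbitrary finitely generated torsion groups, for which Norin, Osajda and Przytycki conjectured a fixed point on every finite-dimensional CAT(0) complex.

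First, we disprove this conjecture for complexes with piecewise smooth metrics, in the lowest possible dimension. For every odd prime $p$, an infinite two-generator $p$-group acts properly on a locally finite $3$-dimensional $\cat{-1}$ complex.

Second, the same group acts on a $2$-dimensional complete CAT(0) space with no fixed point in the space or its boundary.

Third, the conjecture holds in all dimensions for complexes with finitely many shapes.

Fourth, bounded exponent can be weakened to a growth condition, which holds when elements of length $n$ have order $O(\sqrt{\log n})$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
A finite group of isometries of a complete CAT(0) space fixes a point, and it has long been asked how far this extends to finitely generated torsion groups. It extends to actions on trees \cite{Se} and $\R$-trees \cite{MS}, on finite-dimensional cube complexes \cite{Sa}, and on $2$-dimensional complexes \cite{NOP}. It fails in infinite dimensions, even for Burnside groups \cite{Os}. Norin, Osajda and Przytycki proposed the following.

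\begin{conjecture}[{\cite[Conjecture 1.5]{NOP}}]\label{conj}
A finitely generated torsion group acting on a finite-dimensional $\cat0$ complex has a global fixed point.
\end{conjecture}

The strongest general results are recent. Building on \cite{Iz,IK}, Hou, Izeki, Ji, Karlsson and Wu showed that torsion subgroups of CAT(0) groups are finite. They also proved \cite[Theorem 1.2]{HIJKW} that a finitely generated group of \emph{bounded exponent} is finite if it acts properly on a complete CAT(0) space of bounded geometry, and that it has a fixed point on every finite-dimensional complete CAT(0) space. Schillewaert \cite{Sc} replaced bounded exponent in the second statement by a condition on the action, a uniform elliptic gap, which he verified for cube complexes and Euclidean buildings.

In this paper a \emph{complex} is a simplicial complex with a smooth Riemannian metric on each closed simplex, compatible with passing to faces, and with the induced length metric. \emph{Automorphisms} are simplicial and preserve these metrics. This is the definition that \cite{NOP} uses in dimension two, where the complex is also required to be complete and to have finitely many isometry types of simplices at each vertex. Our first theorem meets these requirements.

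\begin{thm}\label{thm:complex}
Let $p$ be an odd prime. There is an infinite $p$-group $\Gamma$, generated by two elements, that acts properly by automorphisms on a complete, locally finite, $3$-dimensional $\cat{-1}$ complex.
\end{thm}

A proper action of an infinite group has no fixed point, so Conjecture \ref{conj} is false in this setting. By \cite[Corollary 1.3]{NOP}, there is no such example in dimension two. For spaces that are not complexes, the fixed-point property already fails there.

\begin{thm}\label{thm:two}
The group $\Gamma$ of Theorem \ref{thm:complex} acts isometrically on a complete $\cat0$ space $Z$ of dimension $2$ with no fixed point in $Z\cup\partial Z$.
\end{thm}

Hence the fixed-point theorem of \cite{HIJKW} does not extend to all torsion groups in any dimension greater than one.

Conjecture \ref{conj} can also be read with the finiteness assumption of Bridson and Haefliger, and then it is true. Say that a complex has \emph{bounded shapes} if, for some $L$, every simplex is $L$-bi-Lipschitz to the standard simplex in barycentric coordinates. After barycentric subdivision, this covers all $M_\kappa$-polyhedral complexes with finitely many shapes \cite[I.7]{BH} and their cellular isometries.

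\begin{thm}\label{thm:shapes}
Let a finitely generated group act by automorphisms on a finite-dimensional $\cat0$ complex with bounded shapes. If every element fixes a point, then there is a global fixed point. In particular, this holds for torsion groups.
\end{thm}

For these complexes, this also confirms the conjecture of Haettel and Osajda on locally elliptic actions \cite[Section 2.1]{HO}. We obtain it from Schillewaert's theorem by proving that the elliptic gap always holds.

The fourth result extends both parts of \cite[Theorem 1.2]{HIJKW} to groups of unbounded exponent. For a torsion group with a finite generating set, let $\per(n)$ be the largest order of an element of word length at most $n$.

\begin{thm}\label{thm:period}
Let $G$ be a finitely generated torsion group with
\begin{equation}\label{eq:dini}
 \sum_{k\ge1}\frac1{\per(2^k)^2}=\infty ,
\end{equation}
for instance with $\per(n)=O(\sqrt{\log n})$.
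\begin{itemize}
\item[(1)] If $G$ acts properly on a complete $\cat0$ space of bounded geometry, then $G$ is finite.
\item[(2)] Every isometric action of $G$ on a finite-dimensional complete $\cat0$ space has a global fixed point.
\end{itemize}
\end{thm}

Petschick \cite{Pe} constructed infinite residually finite torsion groups for which $\per$ grows much more slowly than $\sqrt{\log n}$. By the solution of the restricted Burnside problem, they have unbounded exponent.

We do not know whether Theorem \ref{thm:complex} holds for a Hadamard manifold, or for a piecewise Euclidean complex with infinitely many shapes. We also do not decide whether \eqref{eq:dini} can be removed from part (1), or how far it can be weakened in part (2).

\subsection{Some corollaries}

\subsubsection{The Tits alternative}
Ji and Wu \cite{JW} proved the Tits alternative for finitely generated groups acting properly on visibility spaces with bounded packing. An infinite finitely generated torsion group is not virtually solvable and has no nontrivial free subgroup. So Theorem \ref{thm:complex} shows that bounded packing cannot be replaced by finite dimension.

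\begin{cor}
The Tits alternative fails for finitely generated groups acting properly on proper $3$-dimensional $\cat{-1}$ spaces.
\end{cor}

\subsubsection{Drift}
The key lemma of \cite{HIJKW} gives zero drift for groups of bounded exponent. Theorems \ref{thm:two} and \ref{thm:known}(3) show that torsion alone is not enough.

\begin{cor}
Every simple random walk on the torsion group $\Gamma$ has positive drift in $Z$.
\end{cor}

\subsubsection{Buildings}
The Davis realization of a building of finite rank is a CAT(0) complex with finitely many shapes \cite{Da}. Theorem \ref{thm:shapes} therefore gives the following; compare \cite[Conjecture 1.2]{Mq}, and see \cite{HO,Sc} for Euclidean buildings.

\begin{cor}
Let a finitely generated group act by type-preserving automorphisms on a building of finite rank. If every element fixes a point of the Davis realization, then so does the group.
\end{cor}

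\subsection{Methods}
The idea of making a torsion group by coning off closed geodesics one at a time is due to Gromov \cite{Gr87}; see also \cite{DG}. The difficulty is to keep an exact curvature bound and a fixed dimension at every stage, because a closed geodesic in a singular space may run along itself many times. For uniform small cancellation presentations, Gromov \cite{Gr01} dealt with such overlaps by folding the discs together; see also \cite{Br,Mt}.

We remove the overlaps instead. We attach a triangle along part of the geodesic and bend its side slightly, so that the geodesic takes a shortcut through it. The negative curvature of the neighbouring faces pays for the bend. Each shortcut replaces two consecutive letters of a cyclic word by one letter, so after finitely many steps the geodesic is simple and can be capped off.

The resulting $2$-complexes have a rescaled ultralimit, which gives Theorem \ref{thm:two}. This use of ultralimits is standard; see \cite{IK,HIJKW}. For Theorem \ref{thm:complex}, we perform the successive changes at greater and greater heights in a cusp, so that each compact region is changed only finitely often. Changing a metric slowly along a warped product is a familiar device, used for example in \cite{FJ}.

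Theorem \ref{thm:period} combines the block swap of \cite[Lemma 3.2]{HIJKW} with Gromov's Wirtinger inequality \cite{Gr01}.

\section{CAT(0) geometry}

\subsection{Gluing, warping and orbispaces}
The dimension of a CAT(0) space is the supremum of the covering dimensions of its compact subsets. We use four standard facts, in which $\kappa\le0$.

\begin{itemize}
\item[(G1)] A Riemannian manifold of sectional curvature at most $\kappa$ is locally $\cat\kappa$ \cite[II.1A.6]{BH}. A domain whose smooth boundary has nonnegative second fundamental form is locally convex \cite{Bi}.
\item[(G2)] Gluing $\cat\kappa$ spaces along isometric complete convex subsets gives a $\cat\kappa$ space, in which the pieces are convex \cite[II.11.1]{BH}.
\item[(G3)] For a space $X$ with metric $h$, let $W(X)$ be $\R\times X$ with the warped metric $dt^2+e^{-2t}h$. If $X$ is $\cat0$, then $W(X)$ is $\cat{-1}$ \cite[Theorem 1.1]{AB}, and $[t_0,\infty)\times C$ is convex for every convex $C\subset X$.
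\item[(G4)] A complete connected orbispace with locally $\cat\kappa$ charts is the quotient of a complete $\cat\kappa$ space by its orbifold fundamental group, and the point stabilizers are the local groups \cite[III.$\mathcal G$.2.15]{BH}.
\end{itemize}

Our orbispaces are ordinary metric spaces away from certain points, where the chart is a Riemannian manifold, possibly with convex boundary, modulo a finite group of rotations.

\subsection{Metrics in Fermi coordinates}
A surface metric $dr^2+J(s,r)^2ds^2$ has curvature $-J_{rr}/J$. Negative curvature is therefore strict convexity of $J$ in $r$.

\begin{lem}\label{lem:interp}
Let $f_\pm(s,r)$ be smooth and defined for $r$ near $r_\pm$, where $r_-<r_+$ and $s$ ranges over a compact interval or a circle. Suppose that $\partial_r^2f_\pm>0$, and that for every $s$ the tangent line to $f_\pm(s,\cdot)$ at $r_\pm$ passes strictly below the point $(r_\mp,f_\mp(s,r_\mp))$. Then there is a smooth $f(s,r)$, defined for $r_-\le r\le r_+$, that has $f_{rr}>0$ and equals $f_\pm$ near $r_\pm$.
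\end{lem}

\begin{proof}
We need a positive function $u=f_{rr}$ with given germs at the endpoints and with prescribed values of $\int(r_+-r)u\,dr$ and $\int(r-r_-)u\,dr$. The hypothesis says that both values are positive. Start with a positive function that has the right germs and a very small integral. Add a combination of two fixed bump functions supported in $(r_-,r_+)$, one concentrated near each end. The two coefficients solve a nearly diagonal linear system, so they are positive and smooth in $s$.
\end{proof}

\begin{lem}\label{lem:fermi}
Consider the metric $dt^2+e^{-2t}(dr^2+J^2ds^2)$, where $J=J(t,s,r)>0$ and $t\geq0$. Put
\[
 H=I+\frac1J\begin{pmatrix}J_{tt}-2J_t& e^tJ_{tr}\\ e^tJ_{tr}& e^{2t}J_{rr}-J_t\end{pmatrix}.
\]
\begin{itemize}
\item[(1)] If $H>\frac12I$, then the sectional curvature is less than $-\frac12$.
\item[(2)] The boundary of $\{r\le r_1\}$ has principal curvatures $0$ and $e^tJ_r/J$.
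\item[(3)] Let $J_0(s,r)$ and $J_1(s,r)$ be positive on a compact set, with $\partial_r^2J_i>0$. If $J=(1-\beta(t))J_0+\beta(t)J_1$, where $0\le\beta\le1$ and $\beta',\beta''$ are sufficiently small, then $H>\frac12I$.
\end{itemize}
\end{lem}

\begin{proof}
The metric is $g_B+F^2ds^2$, where $g_B=dt^2+e^{-2t}dr^2$ is hyperbolic and $F=e^{-t}J$. The surfaces $s=\mathrm{const}$ are totally geodesic. The curvature operator is block diagonal, with blocks $-1$ and $-F^{-1}\mathrm{Hess}_BF$; no derivatives in $s$ occur. In the orthonormal frame $\partial_t,\ e^t\partial_r$, the Hessian has entries $F_{tt}$, $\partial_t(e^tF_r)$ and $e^{2t}F_{rr}-F_t$. Thus $F^{-1}\mathrm{Hess}_BF=H$, which proves (1). Part (2) follows by differentiating the metric along the unit normal $e^t\partial_r$.

For (3), let $|\beta'|,|\beta''|\le\eta$. For small $\eta$, the diagonal entries of $H-\frac12I$ are at least $\frac14$ and $ce^{2t}$, with $c>0$ independent of $\eta$ and $t$. The off-diagonal entry is $O(\eta e^t)$. So the matrix is positive definite when $\eta$ is small.
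\end{proof}

\subsection{Drift and fixed points}
Let $G$ have a finite symmetric generating set $S$, and let $Z_n$ be the simple random walk. For an isometric action on $X$, put
\[
 \delta=\inf_{x\in X}\max_{s\in S}d(x,sx),\qquad
 \ell=\lim_{n\to\infty}\tfrac1n\,\mathbb E\,d(x,Z_nx).
\]
The number $\ell$ is the \emph{drift}. The space has \emph{bounded geometry} if, for all $r>\eps>0$, the $\eps$-separated subsets of $r$-balls have bounded cardinality. We quote the following results.

\begin{thm}\label{thm:known}
Let a finitely generated torsion group $G$ act isometrically on a complete $\cat0$ space $X$.
\begin{itemize}
\item[(1)] \cite[Lemma 2.2]{HIJKW} If $\dim X<\infty$, $\delta>0$, and $G$ fixes a point of $\partial X$, then $G$ acts without a fixed point on a complete $\cat0$ space of smaller dimension.
\item[(2)] \cite[Proposition 3.8]{HIJKW} If $\dim X<\infty$ and $G$ has no fixed point in $X$, then $G$ acts on a finite-dimensional complete $\cat0$ space $X'$ with no fixed point in $X'\cup\partial X'$.
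\item[(3)] \cite[Theorem A]{Iz} If $\dim X<\infty$ and $\ell=0$, then $G$ fixes a point of $X\cup\partial X$.
\item[(4)] \cite[Proposition 2.5]{HIJKW} If $X$ has bounded geometry and $\ell=0$, then $\delta=0$.
\item[(5)] \cite[Corollary 11.17]{BGT} If $X$ has bounded geometry, the action is proper, and $\delta=0$, then $G$ is finite.
\end{itemize}
\end{thm}

These statements are specialized to torsion groups. In (3), Izeki's theorem also allows an invariant flat, and such a flat contains a fixed point by Schur's theorem on linear torsion groups. In (5), the cited Margulis lemma makes the image of $G$ virtually nilpotent, hence finite, and the kernel is finite by properness.

\section{Torsion groups acting without a fixed point}

\subsection{Overview}
Fix an odd prime $p$.

\begin{dfn}
An \emph{admissible complex} $Q$ is a compact connected orbispace with locally $\cat0$ charts, made of finitely many smooth triangles with negative curvature and geodesic sides. Its orbifold points, called \emph{cone points}, are finite in number. Near each of them, $Q$ is a smooth disc modulo a rotation whose order is a power of $p$. We write $G(Q)$ for the orbifold fundamental group.
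\end{dfn}

By (G4), $G(Q)$ acts properly and cocompactly on a $2$-dimensional CAT(0) complex, with point stabilizers that are cyclic $p$-groups. So an element of finite order has $p$-power order. An element of infinite order has an axis, which projects to a closed geodesic in $Q$.

The triangles of $Q$ are locally convex. Hence any finite union of geodesic segments becomes a subcomplex after subdivision, and we subdivide freely. Near an interior point of an edge, $Q$ is a union of half-discs, which we call \emph{pages}.

The directions at a point other than a cone point form a metric graph, the \emph{link}. Angles are distances in the link truncated at $\pi$ \cite[Lemma 2.1]{NOP}. At a break of a broken geodesic, call the distance in the link between its two directions the \emph{turn}. The path is a local geodesic exactly when all its turns are at least $\pi$.

\begin{dfn}
A \emph{tower} with \emph{top} $Q$ is an orbispace
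\[
 M=\{(t,x): t\ge0,\ x\in Q^t\},
\]
where $Q^t$ is an increasing family of subcomplexes equal to $Q$ for large $t$. It carries a piecewise smooth metric that is locally $\cat{-\frac12}$ and agrees with that of $W(Q)$ for large $t$.

We say that $Q$ \emph{can be replaced by} $Q'$ if every tower with top $Q$ can be altered, above any given height, into a tower with top $Q'$. Here $Q'$ may depend on the tower and on the height.
\end{dfn}

In the proofs below, $t_0$ denotes a height beyond the given one, near and above which the current tower agrees with the warped product over its top. Our aim is to replace $Q$ by a complex in which a given element has finite order. The simplest replacement is the following.

\begin{lem}\label{lem:page}
Let $\sigma$ be a locally geodesic segment in $Q$ that avoids the cone points. Glue a hyperbolic triangle $P$ to $Q$ by identifying one side with $\sigma$. Then $Q$ can be replaced by $Q\cup_\sigma P$. The same holds when $\sigma$ is a closed geodesic and $P$ is a hyperbolic funnel, except that the new top is not compact.
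\end{lem}

\begin{proof}
Glue $[t_0,\infty)\times P\subset W(P)$ to the tower along $[t_0,\infty)\times\sigma$. Near any point, this is a finite sequence of gluings along convex sets, one for each passage of $\sigma$. So (G2) and (G3) apply. Likewise $Q\cup_\sigma P$ is locally $\cat0$.
\end{proof}

\subsection{A key lemma}
The next lemma bends an edge towards one of its pages.

\begin{lem}[Crease lemma]\label{lem:crease}
Let $w$ be an interior point of an edge $e$ of $Q$, with pages $P_0,\dots,P_m$, where $m\ge1$. For arbitrarily small $\theta>0$, the complex $Q$ can be replaced by an admissible complex $Q'$ with the same underlying space, such that:
\begin{itemize}
\item[(1)] the metric and the tower change only over a prescribed neighbourhood of $w$;
\item[(2)] the two halves of $e$ are geodesics in $Q'$, meeting at $w$ with angle $\pi-\theta$ in $P_0$ and angle $\pi+\theta$ in every other page.
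\end{itemize}
If $m=1$ and $Q$ is a smooth surface near $w$, then so is $Q'$.
\end{lem}

\begin{proof}
\emph{Step 1: making the pages hyperbolic near $w$.}
In Fermi coordinates along $e$, a page has metric $dr^2+J_0^2ds^2$ on a small rectangle $[-a,a]\times[0,a]$. Here $J_0(s,0)=1$, $\partial_rJ_0(s,0)=0$ and $\partial_r^2J_0>0$. Lemma \ref{lem:interp} gives a function $J^*$, strictly convex in $r$, that equals $\cosh r$ near $r=0$ and $J_0$ near $r=a$. Put
\[
 J_1=\rho(s)J^*+(1-\rho(s))J_0 ,
\]
where $\rho$ is a cut-off equal to $1$ near $0$ and supported in $(-a,a)$. Use the same $\rho$ in every page.

Above height $t_0$, pass slowly from $J_0$ to $J_1$ as in Lemma \ref{lem:fermi}(3). The wall $\{r=0\}$ keeps its metric and stays totally geodesic in each page. By (G1) and (G2), the result is a tower with admissible top. So we may assume that all pages have curvature $-1$ near $w$, and we choose a new $t_0$.

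\emph{Step 2: the new top.}
Let $\Delta=[-4,4]^2$ be a small square in the hyperbolic plane, in rescaled Klein coordinates $(x,y)$, with metric $h$. Straight lines are geodesics. Near $w=(0,0)$, the complex $Q$ consists of $m$ copies of $\Delta$ glued along $\{y\ge0\}$, and this common half lies in $P_0$.

Fix a smooth $\chi\colon\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Put $\psi(x)=|x|\chi(x)$. For small $\eps>0$, the curve $y=\eps\psi(x)$ has a corner at $w$. Elsewhere it is geodesic, except where $1<|x|<2$. Set
\[
 h_\eps=e^{2u_\eps}h,\qquad u_\eps=k_\eps(x)\,\bigl(y-\eps\psi(x)\bigr)\,\chi(y).
\]
Since $u_\eps$ vanishes on the curve, the geodesic curvature changes by the normal derivative of $u_\eps$. So we can choose $k_\eps$, supported in $1\le|x|<2$, to make the curve geodesic away from $w$. The function $k_\eps(x)$ is smooth in $(\eps,x)$, and $k_0=0$. Hence $h_\eps$ has negative curvature for small $\eps$.

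Define $Q'$ near $w$ by gluing $m$ copies of $(\Delta,h_\eps)$ along the locally convex set $\{y\ge\eps\psi(x)\}$. Nothing changes near $\partial\Delta$. By (G2), $Q'$ is admissible, and (2) holds with $\theta=2\arctan\eps$.

\emph{Step 3: the new tower.}
Let $\beta\colon\R\to[0,1]$ be smooth, equal to $0$ for $t\le t_0+2$ and to $1$ for $t\ge t_0+3$. Let $\omega=\omega_1(t)\,\omega_2(x,y)\ge0$ be a bump function, where:
\begin{itemize}
\item $\omega_1=1$ near $[t_0+2,t_0+3]$, with support in $(t_0+1,t_0+4)$;
\item $\omega_2=1$ on $[-3,3]^2$, with support in the interior of $\Delta$.
\end{itemize}
On $[t_0,\infty)\times\Delta$, define
\[
 g_0=dt^2+e^{-2t}h_{\eps\beta(t)},\qquad g=e^{-2\eta y\omega}g_0,\qquad
 C=\{y\ge\eps\beta(t)\psi(x)\}.
\]
Fix $\eta>0$ so small that $g$ has curvature less than $-\frac12$ when $\eps=0$. This remains true for small $\eps$. Indeed, it is an open condition on the compact part $t\le t_0+4$, and above that height $g$ is a warped product over $h_\eps$.

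We claim that $C$ is locally convex for $g$ when $\eps$ is small. Let $\nu$ be the inner $g_0$-normal of a smooth part of $\partial C$, so that $dy(\nu)>0$. The second fundamental form for $g$ is a positive multiple of
\begin{equation}\label{eq:II}
 \mathrm{II}_{g_0}+\eta\,\partial_\nu(y\omega)\,g_0 .
\end{equation}

First consider the compact zone $t_0+2\le t\le t_0+3$, $|x|\le2$. For $\eps=0$ we have $\mathrm{II}_{g_0}=0$ and $\partial_\nu(y\omega)=dy(\nu)>0$. So \eqref{eq:II} is positive definite there for all small $\eps$.

Outside this zone, $\partial C$ is a vertical wall over a geodesic in a warped product. Hence $\mathrm{II}_{g_0}=0$ and $\nu$ is horizontal. At such a point either $y=0$, or $\omega$ depends only on $t$ nearby. In both cases $\partial_\nu(y\omega)=\omega\,dy(\nu)\ge0$. Thus \eqref{eq:II} is nonnegative.

Finally, in $|x|<1$ the set $C$ is the intersection of the two smooth domains $\{y\ge\pm\eps\beta(t)x\}$. The same computation applies to each of them, because $h_\eps=h$ there. By (G1), the claim follows.

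Now glue $m$ copies of $([t_0,\infty)\times\Delta,g)$ along $C$. By (G2), the result is locally $\cat{-\frac12}$. It agrees with $W(Q)$ for $t\le t_0+1$ and near the lateral boundary, and with $W(Q')$ for $t\ge t_0+4$. Inserting it into the tower finishes the proof.
\end{proof}

The two lemmas together produce shortcuts.

\begin{lem}\label{lem:chord}
Attach a triangle $P$ along $\sigma$ as in Lemma \ref{lem:page}. Crease at a point $w$ through which $\sigma$ passes only once, with $P_0\subset P$. Let $x,y\in\sigma$ lie on opposite sides of $w$. Then the geodesic of $P$ from $x$ to $y$ meets $\partial P$ only at its endpoints, and there it makes angles in $(0,\theta]$ with $\sigma$.
\end{lem}

\begin{proof}
After creasing, $P$ is a negatively curved quadrilateral with geodesic sides and angles less than $\pi$, so it is $\cat0$. A geodesic of $P$ that is tangent to a side stays in that side, and no geodesic passes through a corner. Since $x$ and $y$ do not lie on a common side, the geodesic between them runs through the interior and makes positive angles with $\sigma$. The triangle $xwy$ has angle $\pi-\theta$ at $w$, so its other two angles sum to at most $\theta$.
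\end{proof}

We call this geodesic the \emph{chord} from $x$ to $y$. It is a local geodesic of the new complex.

\subsection{Making a closed geodesic simple}

\begin{prop}\label{prop:simple}
Let $g\in G(Q)$ have infinite order. Then $Q$ can be replaced by an admissible complex $Q'$, with $G(Q')=G(Q)$, in which $g$ is conjugate to a power of a simple closed geodesic that avoids the cone points.
\end{prop}

\begin{proof}
We only attach triangles along a side and make creases, so the group does not change. Let $\gamma$ be a closed geodesic representing $g$.

\emph{Step 1: avoiding the cone points.}
Suppose that $\gamma$ passes through a cone point $c$. In a small round disc about $c$ in the chart, the lifts of $\gamma$ form finitely many diameters. We remove one rotation orbit of diameters without affecting the others. Finitely many repetitions then move $\gamma$ off all cone points.

Let $x',x,c,y,y'$ lie in this order on the chosen diameter, with $d(c,x)=d(c,y)$. The rotation group has odd order, so $[x',c)$ and $(c,y']$ project to disjoint embedded arcs of $Q$. This is the only use of the assumption that $p$ is odd.

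Apply Lemma \ref{lem:chord} to $[x',x]$ and to $[y,y']$, and reroute $\gamma$ along the two chords. At each of $x',x,y,y'$, the link is the old circle with one arc hanging from it, and the chord points into this arc. So $\gamma$ is still a closed geodesic, and its turns at $x$ and $y$ are at least $\pi+\alpha$ for some $\alpha>0$.

Now regard $[x,c]$ as an edge with two pages, and crease it at an interior point $w$, with $\theta<\alpha$. The disc $D$ about $c$ whose boundary passes through $x$ and $y$ remains smooth and negatively curved, with convex boundary. In $D$, the path $xwcy$ is geodesic except for a corner at $w$.

The geodesic $[x,y]$ of $D$ makes angles at most $\theta$ with this path at its endpoints. Substituting it for the path therefore gives a closed geodesic. Moreover, $[x,y]$ misses $c$. Otherwise it would contain $[y,c]$, and since geodesics of $D$ do not branch, it would continue through $w$ without a corner. Its last part would then be a second geodesic from $w$ to $x$.

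\emph{Step 2: shortening the word.}
The image of $\gamma$ is now a finite graph $U$ that avoids the cone points, and $\gamma$ is a cyclic word in the oriented edges of $U$, without backtracking. The edges of $U$ need not be simplices of $Q$. We use induction on the number of letters of this word.

If $U$ has only one edge, that edge is a simple closed geodesic and $\gamma$ is a power of it. Otherwise the word contains two consecutive letters $a,b$ whose underlying edges are different. Write $\bar a$ for $a$ reversed. Apply Lemma \ref{lem:chord} to $\sigma=ab$, with the crease inside $a$ and away from the other edges of $U$. Choose $\theta$ smaller than every angle between two distinct edge directions at a vertex of $U$.

Let $a'$ be the chord with the same ends as $a$, and let $f$ be the chord with the same ends as $ab$. Their interiors are disjoint. Make the substitutions
\[
 ab\mapsto f,\qquad \bar b\bar a\mapsto\bar f,
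\]
and then replace the remaining letters $a,\bar a$ by $a',\bar a'$. The occurrences of $ab$ and $\bar b\bar a$ do not overlap, because $b\ne a,\bar a$. We obtain a homotopic loop with fewer letters, in the graph made from $U$ by deleting $a$ and adding $a'$ and $f$.

It remains to check that this loop is geodesic. Attaching the triangle changes links in two ways. It adds arcs of length $\pi$ at the interior points of $\sigma$, and hanging arcs at the two ends of $\sigma$. Neither operation changes distances truncated at $\pi$ in the old links. So only the turns at the vertices of $U$ need attention.

Denote the initial direction of an oriented edge by the same letter. Let $A$ be the new arc of length $\pi$ joining $\bar a$ to $b$. Consider a turn $\{\xi,\zeta\}\ne\{\bar a,b\}$ of $\gamma$, and let $\{\xi',\zeta'\}$ be the corresponding turn of the new loop. Each new direction either equals the old one, or lies within $\theta$ of it on an arc attached there. The interior of $A$ contains a new direction only when the old one is $\bar a$.

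A path in the link from $\xi'$ to $\zeta'$ that passes through both $\xi$ and $\zeta$ has length at least $\pi$. The only other possibility, up to symmetry, is that $\xi=\bar a$ and the path leaves $A$ through $b$ before reaching $\zeta$. Since $\zeta\ne b$, such a path has length at least
\[
 \pi-\theta+\angle(b,\zeta)\ge\pi .
\]
The turns $\{\bar a,b\}$ no longer occur. Hence the new loop is a closed geodesic, and the induction is complete.
\end{proof}

\subsection{Capping off a simple closed geodesic}

\begin{prop}\label{prop:cap}
Let $\gamma$ be a simple closed geodesic in $Q$ that avoids the cone points. Then $Q$ can be replaced by an admissible complex $Q'$ with
\[
 G(Q')=G(Q)/\langle\!\langle\gamma^N\rangle\!\rangle ,
\]
where $N>1$ is a power of $p$.
\end{prop}

\begin{proof}
\emph{Step 1: moving $\gamma$ into a smooth annulus.}
Attach a hyperbolic funnel $P$ along $\gamma$, and crease at one point of $\gamma$, with $P_0\subset P$. The shortest loop of $P$ homotopic to $\gamma$ is a simple closed geodesic $\gamma'$. It does not meet $\partial P$, since it would then coincide with $\partial P$, which has a convex corner.

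Let $\lambda$ be the length of $\gamma'$. Take Fermi coordinates $(s,r)\in\R/\lambda\Z\times[-r_0,\infty)$ about $\gamma'$, with $r_0>0$ small and $r$ increasing towards the end of the funnel. The metric is $dr^2+J_0^2ds^2$, where $J_0(s,0)=1$, $\partial_rJ_0(s,0)=0$ and $\partial_r^2J_0>0$.

Choose $r_1>0$ so large that the region $r\ge r_1$ is disjoint from the neighbourhood in which the crease was made. Discard the part $r>r_1$ at all heights. What remains is locally convex, so it is still locally $\cat{-\frac12}$, and its top is compact.

\emph{Step 2: making the free boundary geodesic.}
At $r=-r_0$, the function $J_0$ exceeds $1$, and its tangent line lies below $1$ for all $r\ge0$. So Lemma \ref{lem:interp} gives a function $J_1$, strictly convex in $r$, that equals $J_0$ near $r=-r_0$ and $\cosh(r-r_1)$ near $r=r_1$. Pass slowly from $J_0$ to $J_1$ by Lemma \ref{lem:fermi}(3). Throughout, $J_r\ge0$ on the wall $r=r_1$, so this wall stays convex.

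Shift $r$ so that the free boundary is $r=0$. The new top has metric $dr^2+\cosh^2r\,ds^2$ for $-a\le r\le0$, for some $0<a\le1$. Choose a new $t_0$.

\emph{Step 3: the cap.}
For a large power $N$ of $p$, put
\[
 R=\frac{N\lambda}{2\pi\sinh1},\qquad
 j(r)=\frac{\sinh(1-r/R)}{\sinh1},\qquad
 \tau=-j'(0)=\frac{\coth1}{R}.
\]
The metric $dr^2+j^2ds^2$ on $0\le r\le R$ is that of a disc of curvature $-R^{-2}$ modulo a rotation of order $N$.

Fix a smooth function $\phi$, supported in $(-a,a)$, with $\phi(r)=r$ near $0$. For large $N$, the function $\cosh r-\tau\phi$ is strictly convex on $[-a,0]$. At $0$ it has the same value and derivative as $j$. By Lemma \ref{lem:interp}, there is a smooth function $J^+(r)$ on $[-a,R)$ with positive second derivative such that
\[
 J^+=\cosh r-\tau\phi\quad\text{for } r\le0,\qquad J^+=j\quad\text{for } r\ge1 .
\]
By convexity, $J^+\ge1-\tau\ge\frac12$ on $[-a,1]$.

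Add the cap $\{0\le r\le R\}$ at all heights $t\ge t_0$. On $-a\le r\le R$, use the metric of Lemma \ref{lem:fermi} with
\[
 J=J^++(1-\beta(t))\,\tau\phi ,
\]
where $\beta$ is a fixed smooth function equal to $0$ for $t\le t_0+1$ and to $1$ for $t\ge t_0+2$. This agrees with the old metric near $r=-a$, and also on all of $r\le0$ when $t\le t_0+1$.

The term $e^{2t}J^+_{rr}$ in $H$ is positive. The remaining terms of $H-I$ vanish for $t\ge t_0+2$. For $t\le t_0+2$ they are $O(\tau)$, with a constant independent of $N$. So $H>\frac12I$ when $N$ is large.

Near height $t_0$, the wall $r=0$ is totally geodesic and the bottom of the cap is convex. Hence the cap is glued there along a convex set, and (G1) and (G2) show that we have a tower. Its top carries the metric given by $J^+$, so it is admissible, with one new cone point of order $N$. Van Kampen's theorem gives the fundamental group.
\end{proof}

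\subsection{Proof of Theorem \ref{thm:complex}}
Let $Q_0$ be a hyperbolic pair of pants with geodesic boundary, so that $G(Q_0)$ is the free group $F_2$. Let $M_0=[0,\infty)\times Q_0\subset W(Q_0)$. List the elements of $F_2$ as $g_1,g_2,\dots$

Suppose that a tower $M_k$ with top $Q_k$ has been built, and that $G_k=G(Q_k)$ is a quotient of $F_2$. Choose $t_k$, with $t_k\ge t_{k-1}+2$ if $k\ge1$, such that $M_k$ agrees with $W(Q_k)$ above $t_k$. If $g_{k+1}$ has finite order in $G_k$, put $M_{k+1}=M_k$. Otherwise, apply Propositions \ref{prop:simple} and \ref{prop:cap} above height $t_k+1$. In both cases $g_{k+1}$ has $p$-power order in $G_{k+1}$.

The towers stabilize below every height, so they have a limit $M$, which is locally $\cat{-\frac12}$. Each part $\{t\le t_k\}$ is compact, and a path crossing a slab $\{t_k\le t\le t_k+1\}$ has length at least $1$. Hence $M$ is complete. The part $\{t\le t_k\}$ retracts upwards onto $Q_k$. So the orbifold fundamental group of $M$ is
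\[
 \Gamma=\varinjlim G_k ,
\]
which is a $p$-group generated by two elements.

By (G4), $M=Y/\Gamma$, where $Y$ is a complete, locally compact $\cat{-\frac12}$ space. The action is proper, and all point stabilizers are finite cyclic groups. Every relator we have added is a $p$-th power, so $\Gamma$ surjects onto $(\Z/p)^2$ and is not cyclic. Therefore $\Gamma$ has no fixed point in $Y$. In particular, it is infinite.

It remains to triangulate $Y$. Cut $M$ at the heights where an alteration begins or ends. Each slab is a finite union of products of an interval with a compact surface with corners, and the metric is smooth on each product. In a crease, we use the pieces cut out by $\partial C$ and by $x=0$. At a cutting height, the decompositions from above and below are given by geodesic graphs and boundary curves, so they have a common refinement. The orbifold locus consists of vertical rays over the cone points, which we take as edges.

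Smooth triangulations extend from the boundary of a piece to its interior \cite[\S10]{Mu}. Proceeding by dimension gives a locally finite smooth triangulation of $M$. After subdivision it lifts to a $\Gamma$-invariant triangulation of $Y$, which makes $Y$ a locally finite $3$-dimensional complex. Rescaling makes it $\cat{-1}$. \qed

\subsection{Proof of Theorem \ref{thm:two}}
Let $X_k$ be the $2$-dimensional CAT(0) complex with $X_k/G_k=Q_k$. Let $S\subset F_2$ consist of a free basis and its inverses, and let $\delta_k$ be the value of $\delta$ for the action on $X_k$.

For a proper cocompact action, $\delta=0$ implies a fixed point: move the almost fixed points into a compact set and pass to a subsequence. The group $G_k$ is not cyclic, while its point stabilizers are. Hence $\delta_k>0$.

Choose $x_k\in X_k$ with $\max_{s\in S}d(x_k,sx_k)\le2\delta_k$. Let $Z$ be an ultralimit of the pointed spaces $(X_k,\delta_k^{-1}d,x_k)$. It is a complete CAT(0) space of dimension at most $2$ \cite[Proposition 6]{IK}, and $F_2$ acts on it with $\delta\ge1$. An element of the kernel of $F_2\to\Gamma$ acts trivially on $X_k$ for all large $k$. So the action descends to $\Gamma$, and it has no fixed point in $Z$.

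A CAT(0) space of dimension at most $1$ is an $\R$-tree, on which a finitely generated torsion group has a fixed point \cite[Proposition II.2.15]{MS}. Hence $\dim Z=2$. By the same fact and Theorem \ref{thm:known}(1), $\Gamma$ fixes no point of $\partial Z$. \qed

\section{Complexes with bounded shapes}

We use the following result.

\begin{thm}[{Schillewaert \cite[Theorem A]{Sc}}]\label{thm:sch}
Let a finitely generated group $G$ act isometrically on a finite-dimensional complete $\cat0$ space $X$. Suppose that every element fixes a point, and that there is a constant $C$ with
\begin{equation}\label{eq:gap}
 d(x,\Fix g)\le C\,d(x,gx)\qquad\text{for all } g\in G,\ x\in X.
\end{equation}
Then $G$ fixes a point of $X$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:shapes}]
Let $X$ be the complex and $n$ its dimension. It is bi-Lipschitz to the complex with standard simplices. So it is complete \cite[I.7.13]{BH}, and it has dimension $n$ as a CAT(0) space. It suffices to prove \eqref{eq:gap}.

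Pass to the barycentric subdivision, which still has bounded shapes, with some constant $L$. For each vertex $v$, the barycentric coordinate $\lambda_v$ is $L$-Lipschitz on every simplex, and hence on $X$.

Let $g$ be an automorphism with a fixed point. Let $x$ lie in a simplex $\sigma$, and let $v$ be a vertex of $\sigma$ with $gv\ne v$. The vertices $v$ and $gv$ are barycentres of distinct simplices of the same dimension, so $gv\notin\sigma$. Therefore
\[
 \lambda_v(x)=\lambda_{gv}(gx)-\lambda_{gv}(x)\le L\,d(x,gx).
\]
Let $\eps$ be the sum of $\lambda_v(x)$ over the vertices of $\sigma$ that $g$ moves. Then $\eps\le(n+1)L\,d(x,gx)$. If $\eps<1$, we can write $x=(1-\eps)x'+\eps x''$, where $x',x''\in\sigma$ and $x'$ lies in the face spanned by the fixed vertices. Thus $gx'=x'$ and $d(x,x')\le\sqrt2L\eps$. This proves \eqref{eq:gap}, with $C=\sqrt2(n+1)L^2$, whenever $d(x,gx)<1/((n+1)L)$.

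For a general $x$, let $z$ be the nearest point of $\Fix g$. Let $x_t\in[z,x]$ be the point at distance $t\,d(z,x)$ from $z$. Then
\[
 d(x_t,\Fix g)=t\,d(x,\Fix g),\qquad d(x_t,gx_t)\le t\,d(x,gx),
\]
where the inequality is convexity of the metric. For small $t>0$, the previous estimate applies to $x_t$. Dividing by $t$ gives \eqref{eq:gap} for $x$.
\end{proof}

\section{Groups of slow period growth}

The following is a quantitative form of \cite[Lemma 3.2]{HIJKW}.

\begin{lem}\label{lem:swap}
Let a finitely generated torsion group act isometrically on a complete $\cat0$ space $X$. Fix $x\in X$, and put $a_m=\mathbb E\,d(x,Z_mx)^2$. Then
\[
 a_{2m}\le4\cos^2\Bigl(\frac{\pi}{2\per(2m)}\Bigr)\,a_m .
\]
In particular, \eqref{eq:dini} implies $\ell=0$.
\end{lem}

\begin{proof}
We first recall Gromov's Wirtinger inequality for a closed polygon $(x_i)_{i\in\Z/n}$ in $X$:
\begin{equation}\label{eq:wirt}
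 \sum_i d(x_i,x_{i+2})^2\le4\cos^2(\pi/n)\sum_i d(x_i,x_{i+1})^2 .
\end{equation}
By Reshetnyak's majorization theorem \cite{Re}, there is a planar polygon with the same side lengths whose diagonals are at least as long. Its edge vectors $e_i\in\mathbb C$ sum to zero. The discrete Fourier transform gives
\[
 \sum_i|e_i+e_{i+1}|^2\le\max_{0<k<n}|1+e^{2\pi\sqrt{-1}\,k/n}|^2\sum_i|e_i|^2 ,
\]
and the maximum equals $4\cos^2(\pi/n)$. This proves \eqref{eq:wirt}.

Write $|g|=d(x,gx)$. Let $u,v$ have word length at most $m$, and let $q\le\per(2m)$ be the order of $uv$. The points
\[
 x_{2i}=(uv)^ix,\qquad x_{2i+1}=(uv)^iux
\]
form a closed $2q$-gon. Its side lengths alternate between $|u|$ and $|v|$. The distances $d(x_i,x_{i+2})$ alternate between $|uv|$ and $|vu|$. So \eqref{eq:wirt} gives
\[
 |uv|^2+|vu|^2\le4\cos^2\Bigl(\frac{\pi}{2\per(2m)}\Bigr)\bigl(|u|^2+|v|^2\bigr).
\]
Take $u$ and $v$ independent, each distributed as $Z_m$. Then $uv$ and $vu$ are both distributed as $Z_{2m}$, and taking expectations proves the first assertion.

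By subadditivity and the Cauchy--Schwarz inequality, $\ell^2\le a_m/m^2$ for every $m$. Hence
\[
 \ell^2\le\frac{a_{2^k}}{4^k}\le a_1\prod_{j=1}^k\cos^2\Bigl(\frac{\pi}{2\per(2^j)}\Bigr).
\]
Under \eqref{eq:dini}, the product tends to zero as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
We argue as in \cite[Section 3]{HIJKW}. By Lemma \ref{lem:swap}, every action of $G$ on a complete CAT(0) space has zero drift. Part (1) then follows from Theorem \ref{thm:known}(4) and (5).

For part (2), suppose that some action has no fixed point. Theorem \ref{thm:known}(2) gives an action on a finite-dimensional complete CAT(0) space $X'$ with no fixed point in $X'\cup\partial X'$. This action also has zero drift, which contradicts Theorem \ref{thm:known}(3).
\end{proof}

\end{document}
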